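# The generalized Ramanujan conjecture and Arthur's conjecture on Satake parameters over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be any connected reductive group over a global function field. We prove that the absolute values of the Satake parameters of a discrete automorphic representation of $G$ are given by a single nilpotent orbit of the dual group, as Arthur predicted. We deduce that globally generic cuspidal representations are tempered at every place. There is no restriction on the characteristic or the ramification.

## 1. Results

Let $F$ be the function field of a smooth projective geometrically connected curve $X/\mathbb F_q$, with adeles $\mathbb A$. Let $G$ be a connected reductive group over $F$. A *discrete* representation is an irreducible subrepresentation of $L^2(G(F)\backslash G(\mathbb A),\omega)$, with $\omega$ a unitary central character. Cuspidal representations are always taken to be discrete in this sense.

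Suppose $\pi$ is unramified at $v$, meaning that it has a vector fixed by a hyperspecial subgroup. Its Satake parameter has a polar decomposition $q_v^{\nu_v}c_v$. Here $\nu_v$ is a dominant real cocharacter of $\hat G$, and $c_v$ lies in a compact subgroup of the $L$-group. The component $\pi_v$ is tempered exactly when $\nu_v=0$.

For each nilpotent orbit $O\subset\hat{\mathfrak g}$, fix an $\mathfrak{sl}_2$-triple through $e_O\in O$ whose neutral element $h_O$ is a dominant cocharacter. Let $C_O\subset \hat G$ be the centralizer of the triple.

**Theorem A.** *For every discrete $\pi$ there is a unique nilpotent orbit $O=O(\pi)$ such that $\nu_v=h_O/2$ at every unramified place $v$. If $G$ is split at $v$, one can take $c_v\in C_O$.*

**Theorem B.** *Let $\pi$ be cuspidal.*

1. *If $\pi_v$ is unramified and generic at one place where $G$ is split, then $O(\pi)=0$. So $\pi$ is tempered at all unramified places.*
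2. *If $O(\pi)=0$, every generic local component of $\pi$ is tempered.*

*In particular, a globally generic cuspidal representation of a quasi-split group is tempered at every place.*

**Corollary.** *Let $G$ be semisimple. At every level, the decomposition of cusp forms according to $O(\pi)$ is defined over $\mathbb Q$. At split unramified places, the eigenvalues of $c_v$ are Weil numbers of weight $0$.*

At non-split places Theorem A determines only $\nu_v$. We do not construct a global Arthur parameter or prove a multiplicity formula.

### Previous results

To my knowledge the best earlier results are these.

- Drinfeld and L. Lafforgue [LL] proved the Ramanujan conjecture for $GL_2$ and $GL_n$ respectively. Lomelí [Lo1, Lo3] deduced it for globally generic representations of split classical groups and quasi-split unitary groups.
- Sawin and Templier [ST] proved temperedness at unramified places for split semisimple $G$ in odd characteristic. They assume a "monomial geometric supercuspidal" component and the existence of cyclic base change.
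- Ciubotaru and Harris [CH] proved temperedness at unramified places for absolutely simple $G$. They assume a generic unramified component *and* a tempered component. Under a Weil-number hypothesis at one place, they also obtain $\nu_v=h_O/2$ at split places, up to a list of exceptions.
- Gaitsgory, V. Lafforgue and Raskin [GLR] state the Ramanujan–Arthur decomposition as a conjecture for split groups and everywhere unramified forms. They announce work in progress on its cuspidal case.

### Method

The starting point is the key idea of Bezrukavnikov, Braverman, Finkelberg and Kazhdan [BBFK]. They fuse an Iwahori-equivariant sheaf with Satake sheaves, and read off the resulting monodromy in the coherent realization of the affine Hecke category, one nilpotent orbit at a time. They use this to compute local $L$-factors. In §3 we use it to bound weights, and Koszul duality converts that bound into a bound on cohomological degrees.

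In §4 this gives estimates for counts of shtukas over $\mathbb F_{q^k}$. Using perversity of Hecke kernels and letting $k\to\infty$ is an idea from [ST]. We replace their base change hypothesis by an unconditional identity, Proposition 4.4. Its proof is a norm argument in the tradition of Ihara, Langlands and Kottwitz.

Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$. The letter $C$ denotes constants that may change from line to line.

## 2. An inequality for exponents

Fix a place $x$ at which $G$ is split. Let $d$ be its degree, $Q=q^d$, and $\varpi$ a uniformizer. Choose a split maximal torus and Borel subgroup $T\subset B$ over $F_x$, and a compatible Iwahori subgroup $I$, of volume $1$. Put $\Lambda=X_*(T)$. Identify $\Lambda_{\mathbb R}$ with its dual by an inner product invariant under the Weyl group $W$.

The Bernstein elements $\theta_a$, $a\in\Lambda$, of the Iwahori–Hecke algebra satisfy $\theta_a\theta_b=\theta_{a+b}$. For dominant $a$,
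$$\theta_a=Q^{-(\rho,a)}\,1_{I\varpi^aI}.$$
An *exponent* of a representation is a point $t\in\hat T$ such that some nonzero $I$-fixed vector has eigenvalue $t^a$ under every $\theta_a$. Exponents are the unramified characters occurring in the normalized Jacquet module. Define $\nu(t)$ by $|t^a|=Q^{(a,\nu(t))}$.

Let $\mathcal Z_O\subset\mathbb C^\times\times\hat T$ be the set of $(u,t)$ such that $t$ is conjugate to $h_O(u)z$ for some semisimple $z\in C_O$. Every such $z$ is conjugate into one of finitely many diagonalizable subgroups of $C_O$, so $\mathcal Z_O$ is Zariski closed. It is stable under $W$ and under
$$(u,t)\mapsto(u^k,t^k),\qquad (u,t)\mapsto(-u^{-1},t).\tag{2.1}$$
For the second map, use the Weyl element of $SL_2$ and the fact that $h_O(-1)\in C_O$. Put
$$r(t)=\max\{|h_O|/2:\ (Q^{1/2},t)\in\mathcal Z_O\}.$$

**Theorem C.** *If $\pi$ is discrete, every exponent $t$ of $\pi_x$ satisfies*
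$$(a,\nu(t))\le r(t)\,|a|\qquad\text{for all dominant }a.\tag{2.2}$$

We argue by induction on the semisimple rank. For tori, $\nu(t)=0$. We begin with two reductions.

*Normalized parabolic induction preserves (2.2).* By the geometric lemma, the exponents of a representation induced from a Levi subgroup $M$ have the form $wt$. Here $t$ is an exponent for $M$, and $w$ keeps the positive roots of $M$ positive. If $a$ is dominant, then $w^{-1}a$ is $M$-dominant. Also $r_M(t)\le r_G(wt)$. The claim follows.

*We may assume $G$ is semisimple and simply connected.* Let $\varphi\in\pi$ be an eigenvector for $t$, and choose $g$ with $\varphi(g)\ne0$. Then $g'\mapsto\varphi(g'g)$ is a nonzero automorphic form on $G^{sc}$. It is square-integrable, by Fubini's theorem and local constancy of $\varphi$. After conjugating $T,B,I$ by $g_x$, it is an eigenvector for the image of $t$ in the adjoint group of $\hat G$. Passing to this image does not change $r(t)$. It does not change $\nu(t)$ either, because $\omega$ is unitary.

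In §§3–5, $G$ is semisimple and simply connected.

## 3. The local estimate

Let $\mathrm{Fl}$ be the affine flag variety at $x$, over $\mathbb F_Q$. Let $\Delta_w,\nabla_w,IC_w$ be the standard, costandard and simple perverse sheaves, normalized to have weight $0$ on the cell of $w$. Let $\mathcal D$ be the triangulated category of $I$-equivariant mixed complexes generated by the $\Delta_w(j/2)$. A *constituent* of an object is a simple subquotient of one of its perverse cohomology sheaves.

The Grothendieck ring $\mathbf H$ of $\mathcal D$ is the affine Hecke algebra over $\mathbb Z[u^{\pm1}]$, where $u$ is the class of the twist $(-1/2)$. Setting $u=Q^{k/2}$ gives trace functions over $\mathbb F_{Q^k}$. For dominant $a$ we have $\theta_a=[\Delta_a]$, since translations have even length. The centre of $\mathbf H$ is $\mathbf Z=\mathbb Z[u^{\pm1}][\Lambda]^W$. We view its elements as functions $f(u,t)$.

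Filtering by stalks writes any object of $\mathcal D$ as an iterated extension of pieces $\Delta_w[i](j/2)$. Filtering by costalks does the same with pieces $\nabla_w[i](j/2)$. We call $i$ the *shift* of a piece and $i-j$ its *weight*.

We use three known results.

**(F1) Fusion** [Ga; AB, Theorems 4, 5; BB, §5.1]. For $V\in\operatorname{Rep}\hat G$, the central sheaf $Z(V)$ has class $\operatorname{ch}V\in\mathbf Z$. For perverse $P\in\mathcal D$, the convolution $P*Z(V)\cong Z(V)*P$ is the nearby cycles sheaf of the external product of $P$ with the Satake sheaf of $V$. It is perverse, and its logarithm of monodromy $N$ is induced from that of $Z(V)$. For $P=IC_w$, Gabber's theorem identifies its monodromy filtration with its weight filtration.

For dominant $\mu$, the Verdier dual of the Wakimoto filtration gives an exact sequence
$$0\to\Delta_\mu\to Z(V_\mu)\to R_\mu\to0.$$
All convolution products of its terms are perverse.

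**(F2) Coherent realization** [Be, Theorems 1, 54, 55], in the corrected form stated in [BBFK, §6.1]. After forgetting Weil structures, our complexes are realized as complexes of $\hat G$-equivariant modules over an algebra $\mathbf A$ finite over $\mathcal O(\hat{\mathfrak g})$. This realization has the following properties.

- Convolution does not enlarge supports in $\hat{\mathfrak g}$.
- The functor $-*Z(V)$ becomes $-\otimes V$, and $N$ becomes the tautological endomorphism.
- The support of $IC_w$ is the closure of a nilpotent orbit $O_w$.
- On perverse sheaves supported on $\overline O$, restriction away from $\overline O\setminus O$ is exact up to a fixed shift. It identifies the $IC_w$ with $O_w=O$ with the simple $Z_{\hat G}(e_O)$-equivariant modules $L_w$ over the fibre $\mathbf A_{e_O}$.

**(F3) Koszul duality** [BY, Theorem 5.3.1 and the symmetrizable variant in the introduction]. Let $I^u$ be the pro-unipotent radical of $I$. There is a triangulated equivalence
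$$\Psi:D^b_m(I^u\backslash LG/I)\to D^b_m(I\backslash LG/I^u).$$
It takes $\Delta_w$ to $\Delta_w$, $\nabla_w$ to $\nabla_w$, and the twist $(1/2)$ to $[-1](-1/2)$. Thus **it interchanges the shift and the weight of a piece**. On classes it induces the additive map $\kappa$ that fixes each $[\Delta_w]$ and is semilinear for $u\mapsto-u^{-1}$.

We also note that $O'\subset\overline O$ implies $|h_{O'}|\le|h_O|$. Indeed, comparing orders of nilpotence on $V_\lambda$ gives $(\lambda,h_{O'})\le(\lambda,h_O)$ for all dominant $\lambda$. Hence $|h_{O'}|^2\le(h_{O'},h_O)$.

**Lemma 3.1.** *Let $O_w=O_y=O$, and let $V=\bigoplus V_j$ be the grading by $h_O$. The multiplicity of $IC_y(-j/2)$ in $IC_w*Z(V)$ equals the multiplicity of $L_y$ in $L_w\otimes V_j$. Here $Z_{\hat G}(e_O)$ acts on $V_j$ through its reductive quotient $C_O$.*

*Proof.* By (F2), restriction takes $(IC_w*Z(V),N)$ to $(L_w\otimes V,1\otimes e_O)$. An exact functor preserves monodromy filtrations. So it takes the $j$-th graded piece to $L_w\otimes V_{-j}\cong L_w\otimes V_j$. By (F1), this graded piece is the part of weight $j$. ∎

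Let $\mathbf H_r$ be the $\mathbb Z[u^{\pm1}]$-span of the $[IC_y]$ with $|h_{O_y}|\le2r$.

**Lemma 3.2.** *Let $t_0\in\hat T$ and $r=r(t_0)$. There is $f\in\mathbf Z$ such that:*

- (a) *$f(Q^{1/2},t_0)\neq0$;*
- (b) *$f(-u^{-1},t)=f(u,t)$;*
- (c) *$f$ vanishes on $\mathcal Z_O$ whenever $|h_O|>2r$;*
- (d) *$f\,\mathbf H\subset\mathbf H_r$.*

*Proof.* Let $\mathfrak a_O$ be the kernel of the ring homomorphism
$$\mathbf Z\to K_0(\operatorname{Rep}C_O)[u^{\pm1}],\qquad \operatorname{ch}V\mapsto\sum_j u^j[V_j].$$
Its complexification is the ideal of $\mathcal Z_O$. By Lemma 3.1, $\mathfrak a_O$ kills the subquotient of $\mathbf H$ spanned by the $[IC_w]$ with $O_w=O$.

If $|h_O|>2r$, then $(Q^{1/2},t_0)\notin\mathcal Z_O$. By (2.1), also $(-Q^{-1/2},t_0)\notin\mathcal Z_O$. Choose $f_O\in\mathfrak a_O$ vanishing at neither point. This is possible because a group is not a union of two proper subgroups. Now take
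$$f=\prod_{|h_O|>2r}f_O(u,t)\,f_O(-u^{-1},t).\qquad∎$$

**Lemma 3.3.** *Let $|h_{O_y}|\le2r$ and let $\mu$ be dominant. Then $IC_y*\Delta_{n\mu}$ has weights $\ge-2nr|\mu|-C$, with $C$ independent of $n$.*

*Proof.* Write $P=IC_y$, $J=\Delta_\mu$, $Z=Z(V_\mu)$ and $R=R_\mu$, and denote convolution by juxtaposition. Convolution with $P$ has perverse amplitude in $[-l,l]$, where $l=\ell(y)$. Fix an integer $D>2l$.

The map $R[-1]\to J$ has cone $Z$. Its $D$-th convolution power is a map $R^D[-D]\to J^D$. By the octahedral axiom and the centrality of $Z$, the cone of this power is an iterated extension of shifts of $J^{D-e}Z^e$ with $1\le e\le D$.

For $D\le i\le n$, convolve this map with $P$ on the left and with $J^{i-D}Z^{n-i}$ on the right. By (F1), the source lies in perverse degrees $\ge D-l>l$. The target $PJ^iZ^{n-i}$ lies in degrees $\le l$. So the perverse cohomology of the target injects into that of the cone. Hence every constituent of $PJ^iZ^{n-i}$ is a constituent of some $PJ^{i'}Z^{n-i'}$ with $i'<i$.

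It follows that every constituent of $PJ^n$ is a constituent of some $P'Z^{n-i}$, where $i<D$ and $P'$ is one of the finitely many constituents of $PJ^i$.

Follow a chain of constituents through these $n-i$ convolutions with $Z$. At each step the orbit stays the same or moves into its boundary.

- If it stays equal to $O$, Lemma 3.1 shows that the weight changes by at most $(\mu,h_O)\le2r|\mu|$.
- Otherwise the weight changes by at most the order of nilpotence of $N$ on $Z$. The number of such steps is at most the number of orbits.

So the constituents of $PJ^n$ have weights $\ge-2nr|\mu|-C$. They occur in degrees between $-l$ and $l$, which proves the lemma. ∎

**Proposition 3.4.** *With $y,\mu$ as in Lemma 3.3, there are objects $A_{y,n}\in\mathcal D$ and a constant $C$ independent of $n$ such that:*

- *$[A_{y,n}]=(u^2-1)^{\dim T}\,\kappa[IC_y*\Delta_{n\mu}]$;*
- *$A_{y,n}$ has weights $\le C$;*
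- *$A_{y,n}$ is an iterated extension of $\nabla$-pieces of shift $\ge-2nr|\mu|-C$.*

*Proof.* By Lemma 3.3, the costalks of $IC_y*\Delta_{n\mu}$ give $\nabla$-pieces of weight $\ge-2nr|\mu|-C$.

The $\Delta$-pieces of $IC_y$ have shift $\le\ell(y)$. For a simple reflection $s$, the $\Delta$-pieces of $\Delta_s*\Delta_w$ have shift $0$ or $-1$. So $IC_y*\Delta_{n\mu}$ is an iterated extension of $\Delta$-pieces of shift $\le\ell(y)$.

Forget the left $T$-equivariance and apply $\Psi$, which interchanges shifts and weights. Then take the $!$-pushforward along the $T$-torsor $I\backslash LG/I^u\to I\backslash LG/I$. By the projection formula, this tensors each piece with a complex whose cohomology sheaves are constant with fibre $H^*_c(T)$. That changes shifts and weights by bounded amounts and multiplies the class by $(u^2-1)^{\dim T}$. Finally, $\Delta_w$ has weights $\le0$. ∎

## 4. Counting shtukas

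Choose a smooth affine model $\mathcal G$ of $G$ over $X$ with connected fibres and $\mathcal G(\mathcal O_x)=I$. Put $K=\prod_v\mathcal G(\mathcal O_v)$. By dilatation, $K$ can be made as small as we like away from $x$.

Let $Y$ be the stack of $\mathcal G$-bundles. It is smooth and equidimensional, with affine diagonal. By Lang's theorem and Harder's theorem $H^1(F,G)=1$ [Ha2],
$$Y(\mathbb F_q)=G(F)\backslash G(\mathbb A)/K$$
as groupoids. The same holds over every $\mathbb F_{q^k}$.

Let $\sigma$ be the $q$-Frobenius of the constant field. We write $E'\dashrightarrow E$ for an isomorphism of bundles away from $x$. It has a relative position in the affine Weyl group at each of the $d$ geometric points over $x$. It has *type* $w$ if all these positions equal $w$.

Let $k$ be prime to $d$, let $U\subset Y$ be a quasi-compact open substack, and let $\phi\in\mathbf H$. Write $\phi_k$ for the function obtained from $\phi$ by setting $u=Q^{k/2}$. Define
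$$\tau_k^U(\phi)=\sum_{E\in U(\mathbb F_{q^k})/\cong}\frac1{|\operatorname{Aut}E|}\sum_{\delta:\sigma E\dashrightarrow E}\phi_k(\operatorname{type}\delta).$$
Here automorphisms and the maps $\delta$ are taken over $\mathbb F_{q^k}$. The number $\tau_1^U(\phi)$ is the trace of the Hecke operator $\phi_1$ compressed to functions on $U(\mathbb F_q)$.

### 4.1. A cohomological bound

Put $a(E)=\dim\operatorname{Aut}E$. For an irreducible substack $S\subset Y_{\overline{\mathbb F}_q}$, let $a(S)$ be the generic value of $a$ on $S$. The next argument is modelled on Knop's proof of Vinberg's complexity theorem [Kn].

**Lemma 4.1.** *There is a constant $c$ such that $\dim S+a(S)\le c$ for every irreducible substack $S$.*

*Proof.* We may assume $S$ is closed. Enlarging the Iwahori subgroup at one geometric point over $x$ to the parahoric of a simple affine reflection gives a $\mathbb P^1$-bundle $p:Y_{\overline{\mathbb F}_q}\to Y'$. Put $S'=p^{-1}p(S)$. If $S'\neq S$, then $\dim S'=\dim S+1$ and
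$$a(S')\ge a(pS)-1\ge a(S)-1.$$
So replacing $S$ by $S'$ does not decrease $\dim S+a(S)$.

After finitely many such replacements, $S$ is a union of fibres of every such $p$. These parahorics generate the loop groups. By strong approximation [Pr], any two bundles over $\overline{\mathbb F}_q$ are isomorphic away from $x$. Hence $S=Y_{\overline{\mathbb F}_q}$, and we can take $c=\dim Y+a(Y)$. ∎

**Proposition 4.2.** *Let $A\in\mathcal D$ have weights $\le m$, and be an iterated extension of $\nabla$-pieces of shift $\ge-\alpha$. Then*
$$|\tau_k^U([A])|\le C_{U,A}\;Q^{k(m+\alpha)/2}\,q^{kc}.$$

The constant $c$ is independent of both $U$ and $A$.

*Proof.* Let $p',p$ be the projections from the Hecke stack $\{E'\dashrightarrow E\}$ to its source and target. Put a copy of $A$ at each geometric point over $x$. This gives a complex $A^{\boxtimes d}$ on the Hecke stack. Its cyclic Weil structure has weights $\le dm$, and its trace function over $\mathbb F_{q^k}$ is $[A]_k$.

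Consider the Hecke functor $\mathcal F\mapsto p_!(p'^*\mathcal F\otimes A^{\boxtimes d})$. First replace the kernel by a product of costandard sheaves, attached to a stratum $j$ of relative dimension $l$. The map $p'$ is locally a product, and $p$ is proper on the closure of the stratum. So the functor is $(pj)_*(p'j)^*[l]$. Here $p'j$ is smooth of relative dimension $l$ and $pj$ is affine. By Artin's theorem, this functor is right $t$-exact. Therefore the Hecke functor of $A^{\boxtimes d}$ raises perverse degrees by at most $d\alpha$.

Apply it to the $!$-pushforward of $\overline{\mathbb Q}_\ell$ along a geometric point $E'$. That complex lies in ordinary degrees $\le2a(E')$, on a substack of dimension $-a(E')$. So it lies in perverse degrees $\le a(E')$. The stalk at $E$ of an object in perverse degrees $\le n$ lies in degrees $\le n+a(E)$. By base change,
$$H^i_c(\{E'\dashrightarrow E\},A^{\boxtimes d})=0\qquad\text{for }i>d\alpha+a(E')+a(E).$$
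By constructibility, the total dimension of this cohomology is bounded for $E',E\in U$.

Take $E'=\sigma E$. By the trace formula and Deligne's theorem [De], the inner sum in $\tau^U_k([A])$ is $O(Q^{k(m+\alpha)/2}q^{ka(E)})$. Stratify $U$ by finitely many substacks $S$ on which $a$ is constant. The groupoid cardinality of $S(\mathbb F_{q^k})$ is $O(q^{k\dim S})$, so Lemma 4.1 finishes the proof. ∎

### 4.2. A norm identity

Fix a faithful representation of $\mathcal G$ on a vector bundle $\mathcal V$ such that the morphism $E\mapsto\mathcal V_E$, from $Y$ to the stack of vector bundles, is of finite type [AH, §2]. Let $\Phi$ be the root system of $G$, and put $n_0=|\operatorname{Aut}\Phi|$.

Call $b\in\Lambda$ *generic* if it is strictly dominant and satisfies:

- (G1) $\sum_{g\in\Gamma}gb\ne0$ for every subgroup $\Gamma\subset\operatorname{Aut}\Phi$ with $\Lambda^\Gamma\neq0$;
- (G2) $(\xi,b)\neq0$ for every nonzero weight $\xi$ of an exterior power of $\mathcal V$.

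These conditions exclude finitely many proper subspaces.

**Lemma 4.3.** *Work over a local field $\overline{\mathbb F}_q((\varpi))$ above $x$, with ring of integers $\breve{\mathcal O}$. If $a$ is strictly dominant, every $\gamma\in I\varpi^aI$ is $I$-conjugate to an element $m\in\varpi^aT(\breve{\mathcal O})$. Any group element conjugating one element of $\varpi^aT(\breve{\mathcal O})$ to another lies in $T$.*

*Proof.* Let $I_n=I_n^+T_nI_n^-$, $n\geq1$, be the successive Moy–Prasad subgroups of $I$. For $m\in\varpi^aT(\breve{\mathcal O})$ we have $mI_n^+m^{-1}\subset I_{n+1}$ and $m^{-1}I_n^-m\subset I_{n+1}$. We also have $I_nmI_n=I_n^+mT_nI_n^-$.

Suppose $\gamma=i^+mi^-$ with $i^\pm\in I_n^\pm$. This holds initially with $n=1$. Conjugation by $(i^+)^{-1}i^-$ carries $\gamma$ into $I_{n+1}mI_{n+1}$. Iterate and pass to the limit.

For the last assertion, the conjugating element normalizes $T$. Its image in $W$ fixes $a$, and so is trivial. ∎

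Let $\mathcal X_k(b)$ be the groupoid of pairs $(E,\delta)$ over $\mathbb F_{q^k}$ with $\delta:\sigma E\dashrightarrow E$ of type $b$.

**Proposition 4.4.** *If $b$ is generic and $k\equiv1\pmod{n_0}$, then $\mathcal X_k(b)\simeq\mathcal X_1(kb)$.*

*Proof.* For generic $a$ and any $b'\in\Lambda$, let $\mathcal M(a,b')$ be the groupoid of triples $(E,\gamma,\delta)$ over $\overline{\mathbb F}_q$ such that:

- $\gamma:E\dashrightarrow E$ has type $a$;
- $\delta:\sigma E\dashrightarrow E$ has type $b'$;
- $\gamma\delta=\delta\,\sigma(\gamma)$.

Put $L=F\otimes\overline{\mathbb F}_q$. Let $\breve{\mathbb A}$ be its adeles, and $\breve K$ the group of integral adelic points of $\mathcal G$. An object of $\mathcal M(a,b')$ is given by $g\in G(\breve{\mathbb A})/\breve K$ and $\gamma,\delta\in G(L)$, modulo the action
$$(g,\gamma,\delta)\mapsto(hg,\ h\gamma h^{-1},\ h\delta\sigma(h)^{-1}),\qquad h\in G(L).$$
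The types are the double cosets of $g^{-1}\gamma g$ and $g^{-1}\delta\sigma(g)$.

By Lemma 4.3 we can choose $g$ so that, over $x$, the element $m=g^{-1}\gamma g$ lies in $\varpi^aT(\breve{\mathcal O})$. The element $g^{-1}\delta\sigma(g)$ conjugates $\sigma(m)$ to $m$. So the same lemma gives
$$\sigma(m)=m,\qquad g^{-1}\delta\sigma(g)\in\varpi^{b'}T(\breve{\mathcal O})\quad\text{over }x.\tag{4.1}$$

*Step 1: $\mathcal X_k(b)\simeq\mathcal M(kb,b)$ for every $k\ge1$.* Given $(E,\delta)$, let $\gamma$ be the norm $\delta\,\sigma(\delta)\cdots\sigma^{k-1}(\delta)$. It has type $kb$, because lengths of dominant translations add.

Conversely, given a triple, consider
$$\gamma^{-1}\delta\,\sigma(\delta)\cdots\sigma^{k-1}(\delta):\sigma^kE\dashrightarrow E.$$
By (4.1), this is an isomorphism over $x$ as well. It is a descent datum to $\mathbb F_{q^k}$, compatible with $\delta$. It is effective, because everything is defined over a finite field and automorphisms of $E$ have finite order. The two constructions are mutually inverse.

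It remains to show that $\mathcal M(a,b')\simeq\mathcal M(a,b'+n_0\lambda)$ for all $\lambda\in\Lambda$. We treat each geometric conjugacy class of $\gamma$ separately.

*Step 2: the centralizer is anisotropic.* The class is stable under $\sigma$. The centralizers of its $L$-points are maximal tori, canonically isomorphic to one another by conjugation. They therefore descend to an $F$-torus $S$, with isomorphisms $\iota_\gamma:S_L\to Z_G(\gamma)$ satisfying
$$\delta\,\sigma(\iota_\gamma(\eta))\,\delta^{-1}=\iota_\gamma(\sigma\eta).$$
The element $\gamma$ itself defines a point $\gamma_0\in S(F)$.

The element $m$ depends only on the class. By (4.1), it gives an isomorphism $S_{F_x}\cong T$, under which $\iota_\gamma$ is conjugation by $g$ over $x$. Let $F'/F$ be the splitting field of $S$, with Galois group $\Gamma\subset\operatorname{Aut}\Phi$. Then $x$ splits completely in $F'$.

Let $\xi$ be an $F$-rational character of $S$. Then $\xi(\gamma_0)$ is a unit away from $x$, since $\gamma$ lies in a bounded subgroup there. By the product formula, $(\xi,a)=0$. Thus $\sum_{g\in\Gamma}ga=0$, and (G1) gives $\Lambda^\Gamma=0$. So $S$ is anisotropic.

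*Step 3: in $S(\breve{\mathbb A})$ we can write*
$$\varpi^{n_0\lambda}=\zeta\,\eta^{-1}\sigma(\eta),\qquad \zeta\in S(L),\ \eta\in S(\breve{\mathbb A}).\tag{4.2}$$
Choose a place $x'$ of $F'$ over $x$, and use it to view $\lambda$ as a cocharacter of $S_{F'}$. Its norm is a homomorphism $\beta:\operatorname{Res}_{F'/F}\mathbb G_m\to S$, with $\beta(\varpi_{x'})=\varpi^\lambda$. By Step 2, $\beta$ is trivial on the subgroup $\mathbb G_m$. Hence $\varpi^{|\Gamma|\lambda}$ is the image under $\beta$ of the idele
$$\varpi_{x'}^{|\Gamma|}\Big/\prod_{x''\mid x}\varpi_{x''}.$$
This idele has degree zero on every geometric component of the curve of $F'$. By Lang's theorem, $\sigma-1$ is surjective on $\operatorname{Pic}^0(\overline{\mathbb F}_q)$ and on the unit ideles over $\overline{\mathbb F}_q$. So the idele is a principal idele times an element of the image of $\sigma-1$. Since $|\Gamma|$ divides $n_0$, (4.2) follows.

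*Step 4.* Consider the map
$$(g,\gamma,\delta)\mapsto(\iota_\gamma(\eta)g,\ \gamma,\ \iota_\gamma(\zeta)\delta).$$
It is invertible, commutes with $G(L)$, and preserves the relation $\gamma\delta=\delta\sigma(\gamma)$. It leaves $g^{-1}\gamma g$ unchanged. By (4.2), it multiplies $g^{-1}\delta\sigma(g)$ by $\varpi^{n_0\lambda}$ over $x$ and leaves it unchanged elsewhere. By (4.1), it is the required equivalence.

Finally,
$$\mathcal X_k(b)\simeq\mathcal M(kb,b)\simeq\mathcal M(kb,kb)\simeq\mathcal X_1(kb).\qquad∎$$

### 4.3. Boundedness

Let $\operatorname{ht}(E)$ be the largest degree of a subbundle of $\mathcal V_E$. The degree of $\mathcal V_E$ is independent of $E$. So the substacks $Y^{\le D}=\{\operatorname{ht}\le D\}$ are open and quasi-compact.

**Lemma 4.5.** *There is $C$ such that $\operatorname{ht}(E)\le C(1+|b|)$ for all generic $b$, all $k$, and all $(E,\delta)\in\mathcal X_k(b)$.*

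*Proof.* On $\mathcal V_E$, the poles of $\delta$ have order $O(1+|b|)$. Let $\mathcal W$ be a step of the Harder–Narasimhan filtration at which the slope drops by more than $C_1(1+|b|)$. If $C_1$ is large enough, $\delta$ carries $\sigma\mathcal W$ to $\mathcal W$ generically.

Then the norm $\gamma$ of $\delta$ acts on the line $\det\mathcal W\subset\bigwedge^j\mathcal V_E$ by a $\sigma$-invariant rational function. This function is a unit away from $x$, hence also at $x$. By Lemma 4.3 and (G2), over a local field above $x$ this line lies in the zero weight space of a maximal torus.

A vector fixed by a maximal torus has closed $G$-orbit. Indeed, its Borel orbit is an orbit of a unipotent group, hence closed, and $G/B$ is proper. So some homogeneous invariant polynomial $P$ of positive degree is nonzero on the line. We may take $P$ from a fixed finite set of generators of the invariants over $F$.

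Then $P$ gives a nonzero map $(\det\mathcal W)^{\otimes\deg P}\to\mathcal O_X(D_0)$, where $D_0$ is a fixed divisor. Thus $\deg\mathcal W\le C_2$.

So every vertex of the Harder–Narasimhan polygon either has height at most $C_2$, or has slope drop at most $C_1(1+|b|)$. The polygon is concave with fixed endpoints, so its height is $O(1+|b|)$. ∎

In particular, $\mathcal X_k(b)$ is a finite groupoid. Write $|\mathcal X_k(b)|$ for its cardinality, with objects weighted by $1/|\operatorname{Aut}|$.

## 5. Proof of Theorem C

Let $\mathcal L=L^2(G(F)\backslash G(\mathbb A)/K)$. We use the following standard facts from reduction theory [Ha1] and the spectral decomposition [MW].

**(L1)** We have $\mathcal L=\mathcal L_d\oplus\mathcal L_c$. The continuous part $\mathcal L_c$ is a direct integral of $K$-invariants of representations unitarily induced from discrete representations of proper Levi subgroups [MW, VI.2.1]. The discrete part $\mathcal L_d$ is finite-dimensional. Indeed, at level $K$ there are finitely many cuspidal data up to unramified twist. Their Eisenstein series are rational functions, and $\mathcal L_d$ is spanned by finitely many of their iterated residues [MW, IV.1, V.3].

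**(L2)** The number of isomorphism classes in $Y^{\le D}(\mathbb F_q)$ is bounded by a polynomial in $D$. The $L^2$-norm of any $\varphi\in\mathcal L_d$ outside $Y^{\le D}$ is $O(e^{-\epsilon D})$ for some $\epsilon>0$.

To see (L2), recall that $G(F)\backslash G(\mathbb A)$ is covered by sets $\lambda(\varpi^{-1})\Omega$. Here $\Omega$ is a fixed compact set, and $\lambda$ runs over dominant cocharacters of a maximal $F$-split torus. On such a set, $1+\operatorname{ht}$ is comparable to $1+|\lambda|$. This gives the count. The decay follows from Langlands' criterion for square-integrability and the bound for an automorphic form by its cuspidal exponents [MW, I.4.11, I.4.1].

By the induction hypothesis and §2, the exponents of all fibres of $\mathcal L_c$ satisfy (2.2). Let $\Sigma$ be the finite set of exponents of $\mathcal L_d$, and let $m_t>0$ be the dimension of the generalized eigenspace of $t\in\Sigma$. Suppose that some $t_0\in\Sigma$ violates (2.2).

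**Choices.** Put $r=r(t_0)$, $\nu_0=\nu(t_0)$ and $\Sigma_0=\{t\in\Sigma:\nu(t)=\nu_0\}$. Choose a generic $\mu$ such that
$$(\mu,\nu_0)>r|\mu|,\qquad(\mu,\nu(t))\ne(\mu,\nu_0)\ \text{ for }t\in\Sigma\setminus\Sigma_0.\tag{5.1}$$
Let $f=\sum_\lambda f_\lambda(u)\theta_\lambda$ be given by Lemma 3.2.

Choose a finite set $\Lambda_0\subset\Lambda$ whose elements span all functions on $\Sigma_0$. By Lemma 3.2(a), for each $n$ there is $\lambda_0\in\Lambda_0$ such that $b=n\mu+\lambda_0$ satisfies
$$\sum_{t\in\Sigma_0}m_t\,f(Q^{1/2},t)\,t^b\ne0.\tag{5.2}$$
Take $n$ so large that $b+\lambda$ is generic whenever $f_\lambda\neq0$.

From now on, constants $C$ are independent of $n$, and $k$ runs over the positive integers congruent to $1$ modulo $dn_0$. For a sequence $(z_k)$, define its growth rate by
$$\operatorname{gr}(z_k)=\limsup_{k}\tfrac1k\log_Q|z_k|.$$
We study the Hecke operators
$$B_k=\sum_\lambda f_\lambda(Q^{k/2})\,\theta_{k(b+\lambda)}$$
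on $\mathcal L$, and their discrete traces
$$S_k=\operatorname{tr}(B_k\mid\mathcal L_d)=\sum_{t\in\Sigma}m_t\,f(Q^{k/2},t^k)\,t^{kb}.$$

**Lower bound.** Expand $S_k$ as a finite linear combination of sequences $z^k$. The bases $z$ coming from $t$ satisfy $\log_Q|z|=n(\mu,\nu(t))+O(1)$. By (5.1), for large $n$ the bases coming from $\Sigma_0$ have different absolute values from all the others.

By (5.2), the part of $S_k$ coming from $\Sigma_0$ is nonzero at $k=1$. So at least one of its terms survives when we collect equal exponentials on our arithmetic progression. The growth rate of an exponential sum is that of its largest surviving term. Hence
$$\operatorname{gr}(S_k)\ge n(\mu,\nu_0)-C.\tag{5.3}$$

**The geometric side.** By Lemma 4.5, there is a quasi-compact open $U\subset Y$ containing the bundles of all the $\mathcal X_k(b+\lambda)$. It depends on $n$ but not on $k$. By the same lemma, for large $k$ the bundles of $\mathcal X_1(k(b+\lambda))$ lie in $Y^{\le k^2}$.

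Let $\Pi_k$ be the projection of $\mathcal L$ onto functions supported in $Y^{\le k^2}$. For large $k$, Proposition 4.4 gives
$$\begin{aligned}\operatorname{tr}(B_k\Pi_k)&=\sum_\lambda f_\lambda(Q^{k/2})\,Q^{-k(\rho,b+\lambda)}\,|\mathcal X_1(k(b+\lambda))|\\&=\sum_\lambda f_\lambda(Q^{k/2})\,Q^{-k(\rho,b+\lambda)}\,|\mathcal X_k(b+\lambda)|\ =\ \tau_k^U(f\theta_b).\end{aligned}$$

By Lemma 3.2(d), $f\theta_{\lambda_0}=\sum_yp_y(u)[IC_y]$, where every $y$ satisfies $|h_{O_y}|\le2r$. Only finitely many pairs $(y,p_y)$ occur as $n$ varies. Thus
$$f\theta_b=\sum_yp_y(u)\,[IC_y*\Delta_{n\mu}].$$
On the other hand, $f\theta_b=\sum_\lambda f_\lambda(u)[\Delta_{b+\lambda}]$ is fixed by $\kappa$, by Lemma 3.2(b). Therefore
$$(u^2-1)^{\dim T}f\theta_b=\sum_yp_y(-u^{-1})\,[A_{y,n}].$$
Propositions 3.4 and 4.2 now give
$$\operatorname{gr}\big(\operatorname{tr}(B_k\Pi_k)\big)\le nr|\mu|+C.\tag{5.4}$$

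**The continuous spectrum.** Each fibre of $\mathcal L_c$ is an orthogonal sum of irreducible unitary modules over the Iwahori–Hecke algebra. These have dimension at most $|W|$, and each $\theta_a$ has uniformly bounded norm on them. On such a module with exponent $t$,
$$B_k=f(Q^{k/2},t^k)\,\theta_b^{\,k}.$$

- If $r(t)>r$, the scalar vanishes, by (2.1) and Lemma 3.2(c).
- If $r(t)\le r$, the scalar is $O(Q^{Ck})$. By (2.2), the spectral radius of $\theta_b$ is at most $Q^{r|b|}$. Triangularizing in an orthonormal basis gives $\|\theta_b^k\|=O_b(k^{|W|}Q^{kr|b|})$, uniformly in the module.

Hence
$$\operatorname{gr}\big(\|B_k|_{\mathcal L_c}\|\big)\le nr|\mu|+C.\tag{5.5}$$

**Conclusion.** Let $P_d$ and $P_c$ be the projections onto $\mathcal L_d$ and $\mathcal L_c$. Then
$$S_k=\operatorname{tr}(B_k\Pi_k)-\operatorname{tr}(B_kP_c\Pi_k)+\operatorname{tr}\big(B_kP_d(1-\Pi_k)\big).$$
The first term is bounded by (5.4). By (L2), the rank of $\Pi_k$ is polynomial in $k$, so the second term is bounded by (5.5). The third term tends to $0$, because $\|B_k\|$ grows at most exponentially while $\|P_d(1-\Pi_k)\|=O(e^{-\epsilon k^2})$.

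So $\operatorname{gr}(S_k)\le nr|\mu|+C$. Together with (5.3), this gives $n(\mu,\nu_0)\le nr|\mu|+C$ for all large $n$, contradicting (5.1). Since $K$ was arbitrarily small away from $x$, Theorem C follows. ∎

## 6. Proof of Theorem A and the Corollary

Now $G$ is again any connected reductive group.

**Split places.** Suppose $G$ is split at $x$, and $\pi_x$ has a vector fixed by a hyperspecial subgroup $K_0\supset I$. Let $s$ be its Satake parameter and put $r=r(s)$. The exponents of $\pi_x$ are $W$-conjugate to $s$. So Theorem C gives, on the finite-dimensional space $\pi_x^I$,
$$\|\theta_a\|\le C(1+|a|)^CQ^{r|a|}\qquad\text{for dominant }a.$$

Let $e_0$ be the projector onto $K_0$-invariants. The spherical operator $Q^{-(\rho,a)}1_{K_0\varpi^aK_0}$ is $e_0\theta_ae_0$ times a scalar bounded independently of $a$. By the Lusztig–Kato formula, the operator with Satake transform $\operatorname{ch}V_\lambda$ is a combination of these operators with $a\le\lambda$. Its coefficients are bounded by weight multiplicities. Hence
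$$|\operatorname{tr}(s\mid V_\lambda)|\le C(1+|\lambda|)^CQ^{r|\lambda|}.$$
By Weyl's formula, $\sum_w(ws)^{n\lambda}$ is a signed sum of at most $|W|$ irreducible characters, whose highest weights have norm at most $n|\lambda|+C$. Letting $n\to\infty$ gives $|s^\lambda|\le Q^{r|\lambda|}$ for all $\lambda$. That is, $|\nu(s)|\le r$.

After conjugation, write $s=h_O(Q^{1/2})z$ with $z\in C_O$ and $|h_O|=2r$. The Weyl element of $SL_2$ fixes $z$ and negates $h_O$. So $\nu(z)$ is orthogonal to $h_O$, and
$$|\nu(s)|^2=|h_O|^2/4+|\nu(z)|^2.\tag{6.1}$$
Therefore $\nu(z)=0$. This proves Theorem A at $x$, with an orbit that might depend on $x$.

**All places.** This step is as in [ST] and [CH]. The representation $\pi$ is a subquotient of a representation induced from a twist of a cuspidal representation of a Levi subgroup. So [VL] and [GeLa] give a semisimple $\ell$-adic parameter $\phi:W_F\to{}^LG$ compatible with the Satake parameters at all unramified places.

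By [LL, VII.6] and [De, 1.3], every irreducible lisse Weil sheaf on a smooth curve is pure of some real weight. Thus the composition of $\phi$ with any representation of ${}^LG$ is graded by weights, compatibly with tensor products. This grading is a real cocharacter of $\hat G$ commuting with $\phi$. Half of it is conjugate to $\nu_v$ at every unramified $v$.

So $\nu_v$ is independent of $v$. Split unramified places exist by Chebotarev's theorem, and $h_O$ determines $O$. This proves Theorem A. ∎

**Proof of the Corollary.** Identity (6.1) holds for every orbit $O$ with $(Q^{1/2},s)\in\mathcal Z_O$. So $O(\pi)$ is the unique such orbit with $|h_O|$ maximal. This description is invariant under $\operatorname{Aut}(\mathbb C)$, since neither the sign of $Q^{1/2}$ nor multiplication of $s$ by a central element affects it.

The space of cusp forms of given level is finite-dimensional and defined over $\mathbb Q$. Hence its decomposition by orbits is defined over $\mathbb Q$, and the eigenvalues of $z$ are algebraic. Applying (6.1) to each conjugate of $\pi$ shows that all conjugates of these eigenvalues have absolute value $1$. ∎

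## 7. Proof of Theorem B

**(1)** Let $s$ be the Satake parameter at the given place. Theorem A gives $\operatorname{Ad}(s)e_O=q_ve_O$. If $O\ne0$, some root of $\hat G$ therefore takes the value $q_v$ on $s$. In that case the unramified representation with parameter $s$ is not generic [Li]. So $O=0$.

**(2)** We use the familiar link between genericity and the adjoint $L$-factor, going back to Gross–Prasad and Rallis. The inputs are as follows.

- (a) Irreducible representations of $G(F_v)$ have semisimple parameters. These are compatible with parabolic induction and with the global parameter [GeLa].
- (b) The semisimple parameter of a tempered representation underlies a Weil–Deligne parameter that is pure of weight $0$ [GHS, Theorem 1.2].
- (c) For generic representations, the Langlands–Shahidi $\gamma$-factors [Lo2] equal the $\gamma$-factors of these parameters [GaLo, GeLa].

Since $O(\pi)=0$, the global parameter $\phi$ is pure of weight $0$. By [De, 1.8.4], its local Weil–Deligne parameter $(\phi_v,N)$ is pure of weight $0$. So its adjoint $L$-factor is regular at $1$.

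The centralizer of $\phi_v$ acts on the vector space of all monodromy operators compatible with $\phi_v$. The orbit of an operator $N'$ is open exactly when the adjoint $L$-factor of $(\phi_v,N')$ is regular at $1$. Indeed, an invariant form identifies the dual of the cokernel of the tangent map with the Frobenius eigenspace that produces a pole at $1$. In particular, $N$ lies in the unique open orbit.

Suppose $\pi_v$ is generic but not tempered. Then it is the Langlands quotient of $\operatorname{Ind}_P^G(\tau\otimes\chi)$. Here $P$ is proper with Levi subgroup $M$, the representation $\tau$ is tempered and generic, and $\chi$ is a positive real character in the open chamber. By (a) and (b), we may take $\phi_v=\phi_\tau\chi$, where $(\phi_\tau,N_\tau)$ is pure of weight $0$.

The adjoint representation of $(\phi_\tau\chi^z,N_\tau)$ decomposes as
$$\hat{\mathfrak g}=\mathfrak n_z^-\oplus\hat{\mathfrak m}\oplus\mathfrak n_z^+.$$
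For $z>0$, these summands are sums of pure representations of negative, zero and positive weights respectively. So $(\phi_v,N_\tau)$ is not pure, and $N_\tau$ is not conjugate to $N$. Its adjoint $L$-factor therefore has a pole at $1$. Only $\mathfrak n_1^+$ can produce that pole. Also, $L(0,\mathfrak n_1^-)$ is finite.

Let $J(z)$ be the long intertwining operator on $\operatorname{Ind}_P^G(\tau\otimes\chi^z)$. Let $\Omega(z)$ and $\Omega'(z)$ be the Whittaker functionals on its source and target. They are holomorphic and nowhere zero. The local coefficient $c(z)$ is defined by
$$\Omega(z)=c(z)\,\Omega'(z)\circ J(z).$$
By (c) and multiplicativity, $c(z)$ equals $L(1,\mathfrak n_z^+)/L(0,\mathfrak n_z^-)$ up to a nowhere vanishing holomorphic factor. So it has a pole at $z=1$.

Since $J$ is holomorphic at $z=1$, the functional $\Omega'(1)$ vanishes on the image of $J(1)$, which is $\pi_v$. The twisted Jacquet functor is exact, and the target has a one-dimensional space of Whittaker functionals. So $\pi_v$ is not generic, a contradiction.

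Finally, a globally generic representation is generic at every place. So (1) and (2) together give the last assertion of the theorem. ∎
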